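# Finite hydrodynamic diameter of volume-preserving and Hamiltonian diffeomorphism groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the identity component of the group of volume-preserving diffeomorphisms of a compact manifold of dimension at least three has finite $L^p$-diameter if and only if the fundamental group is finite. This establishes the conjectured extension of Shnirelman's theorem to all simply connected manifolds. We prove the same dichotomy for the Hamiltonian group of a closed symplectic manifold of dimension $2n\ge4$ when $p\le n$, and in particular for the kinetic energy metric. The exponent is sharp: for $n\ge2$, the group $\mathrm{Ham}(\mathbb{CP}^n)$ has finite $L^p$-diameter exactly when $p\le n$.

## 1. Introduction

Let $M$ be a compact connected Riemannian manifold of dimension $m$ with a volume form $\mu$. We consider two settings.

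* **(V)** $m\ge3$, and $M$ may have boundary. The group $G=\mathrm{Diff}_0(M,\mu)$ consists of the time-one maps of smooth $\mu$-preserving isotopies compactly supported in the interior.
* **(H)** $(M,\omega)$ is closed and symplectic, $m=2n\ge4$, $\mu=\omega^n/n!$, and $G=\mathrm{Ham}(M,\omega)$.

For $1\le p<\infty$ put
$$\|f\|=\inf\int_0^1\|X_t\|_{L^p(\mu)}\,dt,$$
where $X_t$ generates a smooth isotopy in $G$ from the identity to $f$. The $L^p$-metric is $\|fg^{-1}\|$. For $p=2$ it is Arnold's kinetic energy metric.

### Previous results

Shnirelman [S1, S2] proved that the $L^2$-diameter is finite for the cube of dimension at least three. Schiffer and Zizza [SZ] obtained the sharp form of his inequality, again for the cube. The extension to all simply connected manifolds was asserted without proof by Eliashberg and Ratiu [ER], and is recorded as a conjecture in [M] and [BMS].

The diameter is infinite under various hypotheses on $\pi_1(M)$, by work of Eliashberg–Ratiu [ER], Brandenbursky–Kędra [BK] and Marcinkowski [M]. It is infinite for every compact surface. The last case, the sphere, is due to Brandenbursky and Shelukhin [BS].

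Eliashberg and Ratiu proved that the Hamiltonian group of every compact exact symplectic manifold, including the ball, has infinite diameter. For $p>2n$ the $L^p$-metric dominates Hofer's metric, so $\mathrm{Ham}(\mathbb{CP}^n)$ has infinite diameter by [EP1]. To my knowledge, no Hamiltonian group was known to have finite diameter, and the case of $\mathbb{CP}^n$ with $n\ge2$ and $p\le2n$ was open.

### New results

**Theorem A.** *In case (V), for every $1\le p<\infty$, the group $G$ has finite $L^p$-diameter if and only if $\pi_1(M)$ is finite.*

**Theorem B.** *In case (H), for every $1\le p\le n$, the group $G$ has finite $L^p$-diameter if and only if $\pi_1(M)$ is finite.*

**Theorem C.** *For $n\ge2$, the group $\mathrm{Ham}(\mathbb{CP}^n)$ has finite $L^p$-diameter if and only if $p\le n$.*

Theorem A proves the conjecture. Theorem B shows that $S^2$ is the only closed simply connected symplectic manifold whose Hamiltonian group has infinite $L^2$-diameter.

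### Method

An isotopy of bounded length can reproduce any $f\in G$ outside a set of arbitrarily small measure (§3). The difficulty is that the error on this small set may be arbitrarily complicated. We never estimate the error. Instead we show that such errors become *central* in the completion of $G$ (§4). This bounds the norm of every commutator. An approximation by finite groups then reduces any product of commutators to a product of three (§5).

Approximation by permutations of cubes comes from Shnirelman [S1] and, in the symplectic setting, Katok [K]. Lemma 6 uses a displacement commutator, as in [ElP]. It is motivated by the flexibility gained on deleting Lagrangian sets [Bi, SSVZ].

## 2. Preliminaries

Throughout §§2–4, $\pi_1(M)$ is finite, and $p\le n$ in case (H). Constants $C$ may depend on $M$, $p$ and fixed charts. We write $\mathbf S$ for $SL(m,\mathbb R)$ in case (V) and $Sp(2n,\mathbb R)$ in case (H).

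### 2.1. The completion

We have
$$\|f^{-1}\|=\|f\|,\qquad \|fg\|\le\|f\|+\|g\|,\qquad \|fgf^{-1}\|\le \mathrm{Lip}(f)\,\|g\|. \tag{1}$$
So the $L^p$-metric makes $G$ a topological group. All closures in $G$ refer to this topology.

Let $\widehat G$ be the two-sided (Raikov) completion [AT, §3.6]. It is a topological group containing $G$ densely. A sequence in $G$ converges in $\widehat G$ exactly when both it and its sequence of inverses are Cauchy. The norm extends continuously to $\widehat G$ and defines its topology.

### 2.2. Charts and potentials

In all our charts, $\mu$ (respectively $\omega$) is standard. Put $B_r=(-r,r)^m$.

Given a coordinate $x$, we write the coordinates as $(x,y,z)$ with $z\in\mathbb R^{m-2}$. In case (H), $y$ is conjugate to $x$, and a function $H$ generates the field $X$ with $\iota_X\omega=-dH$. In case (V), $y$ is any other coordinate, and $H$ generates $X=-H_y\partial_x+H_x\partial_y$. In both cases the $(x,y)$-components of $X$ are $(-H_y,H_x)$, and $|X|\le C|\nabla H|$.

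A *potential* of a vector field $X$ is a Hamiltonian in case (H), and a primitive of $\iota_X\mu$ in case (V). For $U$ open, $G_U$ is the group generated by time-dependent potentials compactly supported in $U$. We have $G=G_{\mathrm{int}M}$; in case (V) this holds because $H_c^{m-1}(\mathrm{int}M)\cong H_1(M;\mathbb R)=0$.

**Fragmentation.** If $U=\bigcup U_i$, then the groups $G_{U_i}$ generate $G_U$. Indeed, take a partition of unity $\lambda_i$, and let $f^i_t$ have potential $(\lambda_1+\dots+\lambda_i)\alpha_t$. Then $(f^{i-1}_t)^{-1}f_t^i$ has potential $(f_t^{i-1})^*(\lambda_i\alpha_t)$, which is supported in $U_i$ for short times. Now subdivide the time interval.

**Capacity (case (H)).** Let $Z$ be a finite union of affine subspaces of codimension at least $n$ in a chart. Since $n\ge2$ and $p\le n$, logarithmic cutoffs give smooth functions $\chi_i$, equal to $1$ near $Z$, with $\chi_i\to0$ in $W^{1,p}_{\rm loc}$.

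If $H_t$ is compactly supported in the chart and generates $g_t$, then the time-one maps $g^i$ of $(1-\chi_i)H_t$ converge to $g_1$. This is because $g_1^{-1}g^i$ is generated by $-(\chi_iH_t)\circ g_t$. The existence of these cutoffs is our only use of $p\le n$.

### 2.3. Labelled maps

An *isotopy* is a smooth path in $G$ starting at the identity. In case (H) it comes with a Hamiltonian, not necessarily normalized. We multiply isotopies by concatenation and invert them by reversing time. The norm of an isotopy means the norm of its endpoint.

An *arrow* between interior points $a,b$ consists of

* a structure-preserving germ taking $a$ to $b$;
* a path $\gamma$ from $a$ to $b$;
* in case (H), a real number $A$.

Two arrows are identified if their germs agree and the loop $\gamma-\gamma'$ bounds a disc $D$, with $\int_D\omega=A-A'$ in case (H). Arrows compose in the evident way.

An isotopy $f$ defines an arrow at each point $a$, using the germ of $f_1$, the orbit $f_t(a)$, and $A=\int_0^1 H_t(f_t(a))\,dt$. Every arrow arises in this way. We say that $f$ is *trivial at $a$* if this is the identity arrow. Explicitly, $f_1$ is the identity near $a$, and the orbit bounds a disc $D$ which, in case (H), satisfies
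$$\int_D\omega=\int_0^1H_t(f_t(a))\,dt. \tag{2}$$
The difference of the two sides is unchanged when $a$ moves through fixed points and $D$ moves with it. Hence the set of trivial points is open.

Let $P$ be the group of *labelled maps*. Such a map assigns an arrow to each point of an open set of full measure, is locally given by isotopies, and has injective underlying map. We identify labelled maps that agree almost everywhere. Put
$$u(\sigma)=\mu\{a:\sigma\text{ is not trivial at }a\}.$$
This is a conjugation-invariant norm on $P$.

Consider a translation between two coordinate cubes, possibly in different charts. Any arrow over it at one point extends uniquely over the cube so as to be locally given by isotopies. We call the result a *labelled translation*.

Let $\Lambda$ be the group of arrows at a point whose germ is the identity. In case (V), $\Lambda=\pi_1(M)$. In case (H), $\Lambda$ is a central extension of $\pi_1(M)$ by the group of *phases* $\mathbb R/\Pi$, where $\Pi=\omega(\pi_2(M))$.

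Here $\Pi\ne0$, by the Hurewicz theorem applied to the closed symplectic manifold $\widetilde M$. So $\mathbb Q\Pi$ is dense in $\mathbb R$. Every element of $\Lambda$ has a power that is a phase, and therefore becomes torsion after multiplication by an arbitrarily small phase. Since the centre of $\Lambda$ has finite index, finitely many torsion elements generate a finite subgroup.

### 2.4. Moving cubes

The *$\eta$-core* of a cube of side $h$ is the concentric closed cube of side $(1-\eta)h$. To *translate* a closed cube will mean to translate a neighbourhood of it. For each $\eta\in(0,1)$, fix two model isotopies.

**The exchange** is supported inside the union of two adjacent unit cubes. It interchanges their cores by translations, and its square is trivial on the cores. To construct it, use Moser's theorem to interchange the planar cores inside a $2\times1$ rectangle. Multiply the planar Hamiltonian by a cutoff in $z$ equal to $1$ near the cores. In case (H), adjust the phase by a Hamiltonian that is constant near each core.

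**The twist** is supported inside one unit cube and is trivial on its core. Its loop of differentials there generates $\pi_1(\mathbf S)$. To construct it, take a smooth disc containing the planar core, identify it with a round disc preserving area, and rotate once. Then cut off and adjust the phase as before.

Rescaled to cubes of side $h$, both models have speed at most $C_\eta h$.

**Lemma 1.** *Divide a coordinate cube into $N^m$ equal cells. Let $S$ be a set of cells of total volume $v$, and $\pi$ an injection of $S$ into the set of cells. Some isotopy supported in the cube, of length at most $C_\eta v^{1/p}$, permutes all the $\eta$-cores by translations and acts on $S$ by $\pi$.*

*Proof.* Extend $\pi$ to a permutation. By [ACG], it is a product of at most $(2m-1)N$ rounds of disjoint transpositions of adjacent cells. Mark the cores initially in $S$, and perform only the transpositions involving a marked core. Using exchanges, each round has length at most $C_\eta N^{-1}(2v)^{1/p}$. ∎

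## 3. Realizing labelled maps at bounded cost

### 3.1. Finite groups

Cover $M$ by the relative interiors of finitely many closed coordinate cubes $Q$. A face may lie in $\partial M$. In case (H), we require the coordinates to extend slightly beyond $Q$. Choose four *parking points* inside each cube, all distinct.

Consider distinct parking points $a,b$, with $a$ chosen for $Q$, and a homotopy class $\alpha$ of paths from $a$ to $b$. Fix an isotopy with the following properties:

* it is stationary near $a$;
* near $b$, its endpoint is a rational translation into the interior of $Q$;
* $\alpha$ followed by the orbit of $b$ is homotopic to a segment in $Q$.

There are finitely many of these *auxiliary isotopies*.

Now choose finitely many disjoint open sets $V_i$ of full total measure, each carrying the coordinates of a cube $Q$ that contains it. Take them so small that any $V_i,V_j$ (possibly $i=j$) have rational translates in the above neighbourhoods of two parking points of their respective cubes, disjoint from each other and from $V_i\cup V_j$.

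A *cell of level $N$* is a cube of the grid $N^{-1}\mathbb Z^m$ whose closure lies in some $V_i$. Choose labelled translations from one cell to all $k$ cells of that level. They identify the subgroup of $P$ that permutes these cells by labelled translations with
$$\Lambda\wr S_k=\Lambda^k\rtimes S_k.$$
A *swap* interchanges some cubes in pairs by mutually inverse labelled translations, and is trivial elsewhere.

Let $\Lambda_0\subset\Lambda$ be finite and put $F_0=\Lambda_0\wr S_k$. Subdivide each cell into $s=(2|F_0|)^m$ equal subcells. Identify the subcells of the first cell by labelled translations whose paths stay in that cell. This gives
$$F_0\subset F_0^{\,s}\subset F_1=\Lambda_0\wr S_{ks}\subset P,$$
where the first inclusion is diagonal. Repeat the construction with $F_1$, and so on. We call $\mathcal F=\bigcup F_l$ a *tower*.

**Lemma 2.** *Let $\mathcal F$ be a tower.*

*(a) Every $\tau\in\mathcal F$ is a product of six swaps, and also a product of three commutators. All elements used lie in $\mathcal F$ and are supported in the support of $\tau$.*

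*(b) In any central extension of $\mathcal F$, every product of commutators is a product of three commutators.*

*Proof.* (a) Write $\tau=\theta\pi\in F_l$, where $\pi$ is a permutation and $\theta$ consists only of labels. The permutation $\pi$ is a product of two involutions, which are swaps.

Pass to $F_{l+1}$. Let $c$ cyclically permute the $s$ subcells of each cell in the support of $\tau$. Where $\theta$ has label $\lambda$, let $\theta'$ have label $\lambda^i$ on the $i$-th subcell. Since $\lambda^s=1$,
$$\theta=[\theta',c]=(\theta'c\theta'^{-1})c^{-1}.$$
This is one commutator, and a product of four swaps. Each of the two involutions equals $[t,c]$, where $t$ is its restriction to the even-numbered subcells.

(b) Tildes denote lifts; commutators do not depend on their choice. If $a,b$ have disjoint supports, then $[\tilde a,\tilde b]=1$. Indeed, $a\mapsto[\tilde a,\tilde b]$ is a homomorphism from the centralizer of $b$ to an abelian group, and by (a), $a$ is a product of commutators in that centralizer.

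Suppose that $\prod_i[a_i,b_i]=1$ in $F_l$. Let $a_i^j,b_i^j$ be the copies of $a_i,b_i$ in the $j$-th factor of $F_l^{\,s}$. By the preceding paragraph,
$$\prod_i[\tilde a_i,\tilde b_i]=z_1\cdots z_s,\qquad z_j=\prod_i[\tilde a_i^j,\tilde b_i^j].$$
The $z_j$ are central and conjugate, hence equal. In a central extension of a finite group $F$, the transfer $x\mapsto x^{|F|}$ is a homomorphism to the kernel, so it kills commutators. Thus $z_1^s=1$.

So every relation of this form lifts to the extension. Together with (a), this proves (b). ∎

**Lemma 3.** *Given finitely many $\sigma_i\in P$ and $\varepsilon>0$, there are a tower $\mathcal F$, elements $\tau_i\in\mathcal F$ and isotopies $c_i$ such that*
$$\|c_i\|<\varepsilon,\qquad u(\tau_i^{-1}\sigma_ic_i)<\varepsilon,\qquad u(\tau_i)<u(\sigma_i)+\varepsilon .$$

*Proof.* It suffices to obtain errors $O(\varepsilon)$. Let $I$ be the open unit cube.

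*Step 1: linear maps.* Consider those $L\in\mathbf S$ for which there are $b\in G_I$ with $Db=L$ on an open subset of $I$ of measure arbitrarily close to $1$. They form a subgroup. By Vitali's covering theorem, this subgroup is unchanged if $I$ is replaced by a ball or a parallelepiped. Using parallelepipeds, we see that it is normal. Using balls, we see that it contains the rotations in $\mathbf S$. So it is all of $\mathbf S$.

For each $L$, fix $b_L\in G_I$ with $Db_L=L^{-1}$ near a compact set $K_L\subset I$ of measure greater than $1-\varepsilon$.

Suppose a structure-preserving map $F$ is sufficiently $C^2$-close to $L$ on $\bar I$. Then $F^{-1}L$ agrees near $b_L(K_L)$ with some $c_F\in G_I$ generated with speed at most $1$. To see this, join $F^{-1}L$ to the identity on a slightly smaller cube by rescaling to its affine part, followed by a short affine path. Then cut off the potential. The map $Fc_Fb_L$ is locally a translation near $K_L$.

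*Step 2: straightening.* Fix $\sigma=\sigma_i$ and a fine grid of mesh $h$. Discard cells of total measure $O(\varepsilon)$, so that the remaining cells lie in a fixed compact subset of the domain of $\sigma$, and each is mapped into one $V_j$.

Leave alone the cells on which $\sigma$ is trivial. The others have total measure at most $u(\sigma)+O(\varepsilon)$. On each of them, rescale source and target by $h^{-1}$. As $h\to0$, the resulting maps approach a compact set of linear maps in $C^2$. So finitely many of the models $b_L$ suffice.

Applying Step 1 in all these cells simultaneously gives an isotopy $c$ with $\|c\|=O(h)$. The map $\sigma c$ is locally a translation outside measure $O(\varepsilon)$.

*Step 3: rounding.* Choose finitely many disjoint closed cubes with rational vertices, covering all but measure $O(\varepsilon)$, that $\sigma c$ translates. An arbitrarily small change of $c$ near the nontrivial ones makes all translation vectors rational.

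At a common level, each $\sigma_ic_i$ now maps cells injectively to cells, outside measure $O(\varepsilon)$. Extend these partial maps to elements $\tau_i\in\Lambda\wr S_k$.

In case (H), multiply the nontrivial labels by tiny phases to make them torsion. Make the same change to $c_i$ using tiny Hamiltonians supported in the cells and constant on their $\varepsilon$-cores. In both cases, the labels now generate a finite group $\Lambda_0$. ∎

### 3.2. The cost estimate

For $\sigma\in P$ define
$$|\sigma|=\lim_{\varepsilon\to0}\ \inf\{\|f\|: f\text{ an isotopy},\ u(f^{-1}\sigma)<\varepsilon\}.$$
This function is symmetric, subadditive and lower semicontinuous with respect to $u$. For an isotopy $f$, it satisfies $|f|\le\|f\|$ and $|f\sigma f^{-1}|\le\mathrm{Lip}(f_1)|\sigma|$.

**Proposition 4.** *There is a constant $C_0$ such that $|\sigma|\le C_0\,u(\sigma)^{1/p}$ for all $\sigma\in P$.*

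*Proof. Step 1: phases, in case (H).* Consider cells of a fine grid of mesh $h$ in one cube $Q$, of total volume $v$. Call the concentric cubes of side $h/8$ *small cubes*. We claim that some isotopy of length at most $Cv^{1/p}$ returns each small cube to itself identically, with any prescribed phase.

Any subfamily of the small cubes can be translated in parallel along a path of length $l$, at cost $Clv^{1/p}$. Use affine Hamiltonians vanishing at the moving centres, cut off in cubes of side $h/4$.

Move the subfamily by $h/2$ in a $z$-direction, then around a square of side $l$ in the $(x,y)$-plane, then back. The other small cubes are untouched. With the appropriate orientation, the subfamily gains the phase $l^2$.

Fix $l_0>0$ small enough that these motions stay in the chart. Since $\Pi\ne0$, every phase has a bounded nonnegative representative. Write it as
$$\sum_{k=0}^{k_0}n_k(2^{-k}l_0)^2+e,\qquad h<2^{-k_0}l_0\le2h,$$
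with integers $0\le n_k\le C$ and $0\le e\le4h^2$. For each $k$, a bounded number of the trips above realizes the $k$-th terms for all cubes. Realize the remainders $e$ by bump Hamiltonians, which have speed $O(h)$. The total cost is a geometric series bounded by $Cv^{1/p}$.

*Step 2: swaps in one chart.* Let $\tau$ be a swap of cubes of a rational grid in the interior of $Q$, with paths in $Q$. Take $h$ dividing the mesh, and subdivide the cubes into small cubes of side $h/8$. Sorting by position modulo $h$ splits $\tau$ into $8^m$ swaps.

In each of these swaps $\tau'$, the small cubes are concentric with cells of a shifted grid of mesh $h$. For small $h$, these cells lie in a subcube of $Q$ with an even number of cells on each side. Lemma 1, applied to $\frac12$-cores, gives an isotopy $\psi$ with $\|\psi\|\le Cu(\tau)^{1/p}$ that brings every pair to two adjacent cells.

Fix $\eta>0$. Inside each such pair of cells, perform a rescaled copy of a fixed model $ws_0w^{-1}$. Here $s_0$ is the exchange, with parameter $\eta$, of the first small cube and an adjacent cube of the same size. The isotopy $w$ is stationary near the first core, and translates the adjacent core to the core of the second small cube.

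Call the simultaneous isotopy $s$. It interchanges the $\eta$-cores in pairs, its square is trivial on them, and
$$\|s\|\le C_\eta h,\qquad u(s)\le u(\tau').$$
Hence $b=\psi^{-1}s\psi$ agrees with $\tau'$ on the cores, except for phases. Precomposing $\psi$ with an isotopy from Step 1 corrects the phase on the first core of each pair. It is then correct on the second as well, because $b^2$ is trivial there.

The cores have total measure $(1-\eta)^mu(\tau')$, and $u(b)\le u(\tau')$. Therefore $u(b^{-1}\tau')\le C\eta$.

Multiplying the $8^m$ isotopies, we approximate $\tau$ within $C\eta$ in $u$, at cost $Cu(\tau)^{1/p}+C_\eta h$. Let $h\to0$ and then $\eta\to0$. This gives $|\tau|\le Cu(\tau)^{1/p}$.

*Step 3: the general case.* A swap of cells splits into a bounded number of swaps, each interchanging a subset of one $V_i$ with a subset of one $V_j$ along one homotopy class of paths. Conjugate such a swap by two swaps from Step 2, moving these subsets to the parking places. Then conjugate by the appropriate auxiliary isotopy. The result is a swap as in Step 2.

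So the estimate holds uniformly for swaps of cells. By Lemma 2(a), it holds uniformly in all towers. Lemma 3 and lower semicontinuity extend it to $P$. ∎

Let $E$ be the closure of the image of the isotopies in $\widehat G\times P$, where $P$ has the topology given by $u$. It is a subgroup.

**Corollary 5.** *For every $\sigma\in P$ and $\varepsilon>0$, there is $(\xi,\sigma)\in E$ with $\|\xi\|\le C_0u(\sigma)^{1/p}+\varepsilon$.*

*Proof.* We use a back-and-forth argument, as in the open mapping theorem for Polish groups. Start with $f_0=g_0=1$, and put $e_k=u(f_k\sigma g_k^{-1})$. At step $k$, multiply one of the two isotopies on the left by an isotopy $b_k$: the isotopy $f$ if $k$ is odd, and $g$ if $k$ is even.

By Proposition 4, we can make $e_k$ as small as we wish, with $\|b_k\|$ exceeding $C_0e_{k-1}^{1/p}$ by as little as we wish. Let $a_k$ be the isotopy to be modified at step $k+1$. It does not depend on the choice made at step $k$. So by (1), we can arrange that $e_k\to0$ and
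$$\|b_{k+1}\|+\|a_k^{-1}b_{k+1}a_k\|<2^{-k-1}\varepsilon\qquad(k\ge1).$$
Then $f_k$, $g_k$ and their inverses are Cauchy. Take $\xi=\lim f_k^{-1}g_k$, whose norm is at most $\sum\|b_k\|$. ∎

## 4. The kernel of $E\to P$ is central

We first show that a wall with an arbitrarily small hole is no obstacle to approximation.

**Lemma 6.** *There is a constant $\kappa=\kappa(m)$ with the following property. Let $\overline{B_{\kappa r}}$ lie in a chart, let $Y=\{x=0\}$, and let $O$ be a nonempty relatively open subset of $Y\cap B_r$. Put $U=(B_{\kappa r}\setminus Y)\cup O$. Then $G_{B_r}\subset\overline{G_U}$.*

*Proof.* By fragmentation, we may assume that $g$ has a potential supported in a compact set $S\subset B_r$ with
$$(S\cap Y)+v\subset O,\qquad v=(0,v_y,v_z),\quad |v|_\infty<2r.$$
We will find $g'$ arbitrarily close to $g$, with potential supported in a compact set $S'\subset S$, and $\rho$ of arbitrarily small norm with $\rho(S')\subset U$. Then $\rho g'\rho^{-1}\in G_U$ approximates $g$.

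We use a bounded number of flows. Each preserves $x$ and moves points by at most a dimensional constant times $r$. We cut off their generating functions in $B_{\kappa r}\setminus B_{\kappa r/2}$. For large $\kappa$, this does not affect the trajectories starting in $S$.

Fix a bump function $\chi$ equal to $1$ near $0$. The time-one map $\rho_0$ of $v_y\,x\chi(x/\delta)$ translates $Y$ by $v_y$ in the $y$-direction. Its speed is bounded and it is supported in a slab of width $O(\delta)$, so $\|\rho_0\|=O(\delta^{1/p})$. In case (V), do the same in every direction tangent to $Y$, and take $g'=g$. This finishes that case.

In case (H), write $z=(q,q')$ in conjugate coordinates, with $q,q'\in\mathbb R^{n-1}$. Let $a_\theta$ be a smooth $2$-periodic function with $|a_\theta|,|a_\theta'|\le1$, and with $|a_\theta'|=1$ outside the $\theta$-neighbourhood of $\mathbb Z$. Let $\psi$ be the time-one map of
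$$6r\delta\,\chi(x/\delta)\sum_{i=1}^{n-1}a_\theta(q_i/\delta).$$
Then $\|\psi\|=O(\delta^{1/p})$, uniformly in $\theta$.

Let $f$ be generated by a Hamiltonian that depends only on $z$ and time and is supported in $\{|z|_\infty<4r\}$. Choose it so that $f$ translates $\{|z|_\infty\le r\}$ by $v_z$. Set
$$\rho=\rho_0\,(f\psi^{-1}f^{-1})\,\psi .$$
Since $f$ is fixed, (1) gives $\|\rho\|=O(\delta^{1/p})$, uniformly in $\theta$.

Fix a small $\delta$. The set
$$Z=\{x=0,\ q\in\delta\mathbb Z^{n-1}\}$$
is a locally finite union of Lagrangian planes. By the capacity statement in §2.2, we can choose $g'$ with $S'\cap Z=\emptyset$.

Now take $\theta$ so small that every point of $S'\cap Y$ has some $q_i/\delta$ outside the $\theta$-neighbourhood of $\mathbb Z$. The map $\psi$ changes the coordinate $q_i'$ of such a point by $\pm6r$, moving it out of the support of $f$. So $f\psi^{-1}f^{-1}\psi$ agrees with $f$ on $S'\cap Y$.

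Thus $\rho$ translates $S'\cap Y$ by $v$. Since it preserves $x$ on $S'$, we have $\rho(S')\subset U$. ∎

Next we allow the walls to have thickness. Let $\nu_t(x)$ be a vector field on the line, with flow $\phi_t$. The function $-y\nu_t(x)$ generates
$$(x,y,z)\mapsto(\phi_t(x),\,y/\phi_t'(x),\,z).$$
After a fixed cutoff, this isotopy has length at most
$$C\int\big(\|\nu_t\|_\infty+\|\nu_t'\|_{L^p(\mathbb R)}\big)\,dt. \tag{3}$$

Let $B$ be an open coordinate cube, and $W$ a finite union of hyperplanes parallel to its faces. A *scaffold* is the union of a compact subset of $B\setminus W$ and finitely many closed segments in $B$. Each segment must cross one of the hyperplanes perpendicularly and miss the others.

**Lemma 7.** *For every $g\in G_B$ and $\varepsilon>0$, there is a scaffold $T$ such that $\mathrm{dist}(g,G_U)<\varepsilon$ for every open set $U\supset T$.*

*Proof.* The elements having this property for every $\varepsilon$ form a closed subgroup $\Gamma$ of $G_B$, because finite unions of scaffolds are scaffolds. Clearly $G_{B\setminus W}\subset\Gamma$.

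Centre the coordinates at a point lying on just one hyperplane $Y=\{x=0\}$. Take $r$ so small that $\overline{B_{2\kappa r}}\subset B$ misses the other hyperplanes, and let $g\in G_{B_r}$. For small $w>0$ put
$$T=\big(\overline{B_{2\kappa r}}\cap\{|x|\ge w\}\big)\cup\big([-w,w]\times\{0\}\big).$$
Any open $U\supset T$ contains $\{|x|\le w,\ |(y,z)|_\infty<e\}$ for some $0<e<r$.

Apply Lemma 6 with $O=Y\cap B_e$. It gives $g'$ arbitrarily close to $g$, with potential supported in a compact set $S\subset B_{\kappa r}$ such that $S\cap Y\subset O$. For some $0<w_1<w$, all points of $S$ with $|x|\le w_1$ satisfy $|(y,z)|_\infty<e$.

Fix a smooth nondecreasing function $\beta$ with compactly supported derivative and $\beta(x)=x$ on $[-1,1]$. Use $\nu_t(x)=\beta(x/t)$ for $w_1\le t\le w$. Its flow $\phi$ takes $[-w_1,w_1]$ onto $[-w,w]$, satisfies $\phi'\ge1$, and moves points by $O(w)$. So the resulting map $\rho$ takes $S$ into $U$. By (3),
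$$\|\rho\|\le C\int_0^w(1+t^{1/p-1})\,dt\le Cw^{1/p},$$
independently of $U$. Since $\rho g'\rho^{-1}\in G_U$, (1) gives
$$\mathrm{dist}(g,G_U)\le C(1+\mathrm{Lip}\,g)\,w^{1/p}.$$
Hence $g\in\Gamma$.

By fragmentation, $\Gamma\supset G_{B\setminus Z}$, where $Z$ is the union of the pairwise intersections of the hyperplanes. Let $Z'$ be one such intersection. For every open $V\subset B$, the group $G_{V\setminus Z'}$ is dense in $G_V$: use fragmentation and Lemma 6, with $Y\supset Z'$ and $O=(Y\cap B_r)\setminus Z'$. Removing the intersections one at a time shows that $G_{B\setminus Z}$ is dense in $G_B$. So $\Gamma=G_B$. ∎

The next lemma drills the holes. Let $\mathrm{Fr}\to M$ be the principal $\mathbf S$-bundle of unit-volume, respectively symplectic, frames. Call an isotopy $j$ *strongly trivial* on a closed cube if

* $j_1$ is the identity near the cube;
* the loop of frames $Dj_t$ at the centre bounds a disc in $\mathrm{Fr}$, whose projection satisfies (2) in case (H).

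**Lemma 8.** *Let $K$ be a finite union of disjoint closed cubes in a chart, on each of which $j$ is strongly trivial. Let $\gamma$ be a finite union of disjoint segments parallel to coordinate axes, each joining two of the cubes and otherwise missing $K$. Then there are elements of $G$ of arbitrarily small norm that agree with $j_1$ near $K\cup\gamma$.*

*Proof.* Parametrize the given discs by one common disc. Since $m\ge3$, general position makes their projections take distinct values at each parameter. They then contract the loop of framed configurations of the centres.

Taking $1$-jets at the centres is a weak homotopy equivalence from smooth embeddings of disjoint balls to framed configurations. By parametrized isotopy extension, $j_t$ is therefore homotopic, with fixed endpoints, to a path of diffeomorphisms $\phi_t$ that is stationary near $K$. At the centres, this homotopy traces out the given discs up to homotopy relative to the boundary. The maps $\phi_t$ need not preserve the structure, and we now correct them near each segment.

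*Case (V).* Let the segment lie on the $x$-axis, and write $\phi_t^*\mu=J_t\mu$. Precompose $\phi_t$ with the inverse of
$$(x,y,z)\mapsto\Big(x,\int_0^yJ_t(x,y',z)\,dy',\,z\Big).$$
This gives volume-preserving embeddings of a thin tube around the segment. It changes nothing on the segment, near its ends, or at $t=0,1$.

Contract the velocity with $\mu$ and pull back to the tube. The result is a closed $(m-1)$-form vanishing near the ends. The homotopy operator for the normal retraction gives a primitive that vanishes on the segment and near its ends.

Cut off this primitive at distance $\theta$ from the segment, and push it forward. The resulting field is bounded independently of $\theta$, vanishes near $K$, and has support of volume $O(\theta^{m-1})$. Do this for all segments and let $\theta\to0$.

*Case (H).* Prolong a segment $\gamma_0$ inside $K$ to a path $\hat\gamma$ joining the two centres. The symplectic area swept out by $j_t\hat\gamma$ is the difference of the integrals of the Hamiltonian along the orbits of the centres. By (2) and Stokes' theorem, the total area swept out by $\phi_t\gamma_0$ is therefore zero.

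The frames $Dj_t$ along $\hat\gamma$, together with the two discs in $\mathrm{Fr}$, lift the capped square to $\mathrm{Fr}$. By homotopy lifting, the square $\phi_t\gamma_0$ carries symplectic frames equal to $D\phi_t$ on its boundary.

We next make the swept area vanish at *every* time. Choose a small ball on $\gamma_0$, outside $K$, where $\phi_t$ is stationary. In this ball, replace the segment by the graph
$$(q_1,q_1')=\big(\lambda\beta(x)\cos kx,\ \lambda'\beta(x)\sin kx\big),$$
where $\beta$ is a bump function and $(q_1,q_1')$ are conjugate $z$-coordinates. This changes the swept area by $\pm\frac k2\lambda\lambda'\int\beta^2$.

First raise $\lambda$ to a small positive value, with $\lambda'=0$. Then run $\phi_t$, choosing $\lambda'(t)$ to cancel the area swept so far. For large $k$ the graph stays in the ball, and $\lambda'(1)=0$. Finally lower $\lambda$ to zero. We obtain disjoint embedded arcs $\gamma_t$ from the segments to their images under $j_1$, stationary near the ends and otherwise missing $K$.

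The new square is homotopic to the old one relative to its boundary, so it carries frames as above. Since $\pi_2(S^{2n-1})=0$, we can deform these frames, relative to the boundary, so that their first vector is $\partial_x\gamma_t$.

Extend the arcs to embeddings $\Phi_t$ of a tube with these frames as differentials. Choose them equal to the identity at $t=0$ and near the ends, and to $j_1$ at $t=1$. Moser's argument, with the primitive given by the normal retraction, makes them symplectic on a thinner tube and preserves these conditions.

The velocity of $\Phi_t$ has a Hamiltonian on the moving tube that is constant near each end. The two constants agree, because the arcs sweep out no area. Normalize them to zero. Multiply the Hamiltonian by $\chi_i\circ\Phi_t^{-1}$, where $\chi_i$ are the capacity cutoffs for the line through $\gamma_0$. Doing this for all segments gives time-one maps that agree with $j_1$ near $K\cup\gamma$ and whose norms tend to zero. ∎

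**Proposition 9.** *If $(\xi,1)\in E$, then $\xi$ is central in $\widehat G$.*

*Proof.* By fragmentation and density, it suffices to show that $\xi$ commutes with each $g\in G_{B_r}$, where $\overline{B_{4r}}$ lies in a chart. We prove the following.

> For every $\varepsilon>0$ there is $\delta>0$ with this property. If $j$ is an isotopy with $u(j)<\delta$, then there are $a,a',g'\in G$ with $\|a\|,\|a'\|,\|g'g^{-1}\|\le C\varepsilon$ such that $aj_1a'$ commutes with $g'$.

This suffices, because $\xi$ is a limit of isotopies with $u\to0$, and the commutator is continuous on $\widehat G\times\widehat G$.

Choose $\eta<\frac12$ with $\eta^{1/p}<\varepsilon$. Then choose $\delta<\mu(B_{3r}\setminus B_{2r})$ with $C_\eta\delta^{1/p}<\varepsilon$, where $C_\eta$ is the constant of Lemma 1.

Let $u(j)<\delta$. Choose a compact set $A$ of trivial points with $\mu(M\setminus\mathrm{int}A)<\delta$. Divide $B_{3r}$ into cells of side $h=r/N$. Call a cell *good* if it lies in $A$, and *bad* otherwise. For large $N$, the bad cells have total volume less than $\delta$.

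*Step 1: correct the frames.* At each point of $A$, choose a disc witnessing triviality. The obstruction to lifting it to $\mathrm{Fr}$, with boundary $Dj_t$, lies in $\pi_1(\mathbf S)$. Locally the discs can be chosen continuously. By compactness, we may assume that only finitely many obstructions occur.

Multiply $j$ by the appropriate power of the twist in each good cell. It becomes strongly trivial on the good $\eta$-cores. The cost is $O(h)$, with a constant depending on $j$ and $\eta$. Fix $N$ so that this cost is less than $\varepsilon$.

*Step 2: remove the bad cells.* Use Lemma 1 to move the bad cores out of $B_{2r}$, at cost less than $\varepsilon$. After conjugation by this isotopy, $j$ is strongly trivial on every core in $B_{2r}$.

*Step 3: push the cores together.* These cores have side $\ell=(1-\eta)h$ and are separated by gaps of width $\eta h$. In one coordinate $x$ at a time, decrease the gap width $w$ from $\eta h$ to a small $w_0>0$, keeping the centres at
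$$x=(\ell+w)k,\qquad k\in\mathbb Z+\tfrac12.$$
Use $w$ as the time parameter. The field $\nu_w$ equals $k$ near the $k$-th interval and increases by $1$ across each gap. So
$$\|\nu_w\|_\infty\le C/h,\qquad \|\nu_w'\|_{L^p}\le Cw^{-1}(w/h)^{1/p}.$$
By (3), the total cost is at most $C\eta^{1/p}\le C\varepsilon$, independently of $h$ and $w_0$. Conjugate $j$ by this isotopy. It is now strongly trivial on each of the translated cores; let $K$ be their union.

*Step 4: drill.* As $w_0\to0$, these cubes converge to a grid of mesh $\ell$ covering $B_r$. Let $W$ be its system of walls, and take a scaffold $T$ for $g$, $\varepsilon$ and $W$ from Lemma 7. Neither $W$ nor $T$ depends on $w_0$.

For small $w_0$, we have $T\subset K\cup\gamma$, where $\gamma$ consists of disjoint segments across the gaps. By Lemma 8, multiplying $j_1$ on the left by an element of norm less than $\varepsilon$ makes it the identity on an open set $U\supset T$. It then commutes with all of $G_U$. By Lemma 7, $G_U$ contains an element $g'$ within $\varepsilon$ of $g$. ∎

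## 5. Proof of Theorems A and B

**Finite fundamental group.** By Corollary 5 and Proposition 9, $E\to P$ is a central extension. Every element of $P$ has a lift whose first component has norm at most
$$R=C_0\mu(M)^{1/p}+1.$$
Commutators do not depend on the choice of lifts. Hence the first component of *every* commutator in $E$ has norm at most $4R$.

The group $G$ is perfect. In case (H) this is Banyaga's theorem. In case (V) it is Thurston's theorem that the kernel of the flux is perfect in dimension at least three, since here the flux vanishes. See [Ba, Chapters 4–5]. So any $f\in G$ can be written
$$f=[a_1,a_2]\cdots[a_{2l-1},a_{2l}].$$
Choose isotopies to the $a_i$ and apply Lemma 3. We obtain elements
$$\tau_i=a_ic_i\sigma_i$$
of a single tower $\mathcal F$, with $\|c_i\|<\varepsilon$ and $u(\sigma_i)<\varepsilon$. By Corollary 5, they have lifts $(\alpha_i,\tau_i)\in E$ with
$$\alpha_i=a_ic_i\xi_i,\qquad\|\xi_i\|\le C_0\varepsilon^{1/p}+\varepsilon.$$
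Apply Lemma 2(b) to the preimage of $\mathcal F$ in $E$. The product of the $l$ commutators of these lifts is a product of three commutators, so
$$\big\|[\alpha_1,\alpha_2]\cdots[\alpha_{2l-1},\alpha_{2l}]\big\|\le12R.$$
As $\varepsilon\to0$, each $\alpha_i$ converges to $a_i$ in $\widehat G$. Therefore $\|f\|\le12R$.

**Infinite fundamental group.** We use the ball-pushing argument of [BK], with a second ball to deal with the centre of $\pi_1(M)$.

Choose small disjoint balls $B,B'$ and a finite generating set of $\pi_1(M)$. For each generator, choose an isotopy that is stationary on $B'$, carries $B$ around that generator, and ends as the identity on $B$. Given $\gamma\in\pi_1(M)$, let $f$ be the corresponding product of these isotopies.

Any other isotopy with the same endpoint differs from $f$ by a loop in $G$. The orbits of that loop all represent one central element $z\in\pi_1(M)$. So under the new isotopy, the orbits of points of $B$ represent $z\gamma$, and those of points of $B'$ represent $z$.

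By the Švarc–Milnor lemma, the lengths of these orbits bound the corresponding word lengths up to constants. Integrating over $B\cup B'$ and applying Hölder's inequality gives
$$\|f\|\ge\inf_z\,c\,(|z\gamma|+|z|)-C\ge c\,|\gamma|-C,$$
with $c>0$ independent of $\gamma$. Thus the diameter is infinite. ∎

## 6. Proof of Theorem C

For $p\le n$, apply Theorem B. Suppose $p>n$. Give $\mathbb{CP}^n$ the Fubini–Study metric, and let $L$ be the Clifford torus.

We use the Entov–Polterovich quasimorphism [EP1] and the superheaviness of $L$ [BEP, EP2]; see also [E]. After normalization, they give a conjugation-invariant function $\zeta:\mathrm{Ham}(\mathbb{CP}^n)\to\mathbb R$ with the following properties. Let $\phi_H$ be the time-one map of $H$, let $\bar H_t$ be the mean of $H_t$, and put
$$c(H)=\zeta(\phi_H)+\int_0^1\bar H_t\,dt.$$
Then

1. $H\le H'$ implies $c(H)\le c(H')$;
2. if $K$ is autonomous and equals a constant $k$ on $L$, then $c(K)=k$.

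Let $H_t$ have mean zero, and let $\lambda(t)>\max_LH_t$ be smooth. Then $H_t-\lambda(t)\le K$ for some autonomous $K\ge0$ vanishing on $L$. So
$$\zeta(\phi_H)-\int_0^1\lambda\,dt=c(H-\lambda)\le c(K)=0.$$
Take the infimum over $\lambda$ and use conjugation invariance. For every $a\in SU(n+1)$,
$$\zeta(\phi_H)\le\int_0^1\max_{aL}H_t\,dt.\tag{4}$$

Since $p>\dim L$, the Sobolev inequality on $L$ gives
$$\max_{aL}|H_t|^p\le C\int_{aL}\big(|H_t|^p+|dH_t|^p\big).$$
The average over $a$ of the volume measures of the tori $aL$ is invariant, so it is a multiple of $\mu$. Average (4) over $a$, and apply the Hölder and Poincaré inequalities:
$$\zeta(\phi_H)\le C\int_0^1\|H_t\|_{W^{1,p}(\mathbb{CP}^n)}\,dt\le C\int_0^1\|dH_t\|_{L^p}\,dt.$$
Thus $\zeta(f)\le C\|f\|$ for every $f$.

Finally, take an autonomous $K$ with mean zero and $K=1$ on $L$. Then $\zeta(\phi_{TK})=T$, so $\|\phi_{TK}\|\ge T/C$ for all $T>0$. ∎
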